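\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\bG}{\overline{\mathcal G}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\bH}{\mathbf H}
\newcommand{\bS}{\mathbf S}
\newcommand{\bD}{\mathbf D}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
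\newcommand{\fP}{\mathfrak P}
\newcommand{\fq}{\mathfrak q}
\newcommand{\one}{\mathbf 1}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\operatorname{res}_p}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\MT}{\operatorname{MT}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

\begin{document}

\title{Division fields of mixed Tate motives over abelian number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\ge5$ be a prime, $K$ an abelian number field and $S$ a finite set of primes of $K$. We prove that the $p$-adic realizations of the mixed Tate motives over the $S$-integers of $K$ cut out the whole maximal pro-$p$ extension of $K(\mu_p)$ unramified outside $S$ and $p$. No hypothesis on class numbers is needed. For Galois fields that are not abelian, we give a sufficient condition in terms of the unramified Iwasawa module. For totally real and CM fields, this condition follows from the conjectures of Iwasawa and Greenberg. The proofs use Beilinson--Kato elements at the Eisenstein points of Hida families, $p$-adic transcendence, and the equidistribution of Hecke eigenvalues.
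\end{abstract}

\subjclass[2020]{11R23, 11R32 (primary); 11F33, 11F67, 14G32 (secondary)}
\keywords{Mixed Tate motives, restricted ramification, Beilinson--Kato elements, Eisenstein ideal}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p\ge5$, a number field $K$ and a finite set $S$ of primes of $K$. Deligne and Goncharov \cite{DG} constructed the Tannakian category $\MT(\cO_{K,S})$ of mixed Tate motives over the ring of $S$-integers. The $p$-adic realization of such a motive is an iterated extension of Tate twists and is unramified outside $S$ and $p$. The Galois group of the maximal pro-$p$ extension of $K(\mu_p)$ with this ramification therefore maps to the motivic Galois group. The image is Zariski dense \cite{So,HM}. This article asks whether the map is injective.

When $K=\QQ$ and $S=\emptyset$, Brown's theorem \cite{Br} turns this into Ihara's question \cite{Ih,AI} on the pro-$p$ fundamental group of $\PP^1\smallsetminus\{0,1,\infty\}$. Sharifi \cite{Sh02} answered it for odd regular $p$, assuming a conjecture of Deligne that has since been proved in \cite{HM,Br}. Ishii \cite{Is} has studied an analogue for punctured CM elliptic curves, again under a condition on a class number.

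In general the Galois group has relations. They come from class groups, from the splitting of $p$, and from the primes in $S$. Each relation is accompanied by an extra generator, which has no counterpart among the generators of the motivic Galois group. We show that motives nevertheless detect these generators, for every abelian $K$ and every $S$.

\subsection{Set up}\label{subsec_setup}
We fix embeddings of $\overline\QQ$ into $\mathbb C$ and $\Qpb$. They determine a complex conjugation $c$ and a decomposition group $G_{\Qp}$ in $G_\QQ$. We write $\chi$ for the $p$-adic cyclotomic character and $\omega$ for the Teichm\"uller character.

Put $k=K(\mu_p)$, $k_n=K(\mu_{p^n})$ and $k_\infty=K(\mu_{p^\infty})$. Let $X$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $k_\infty$. Let $\Omega_S$ be the maximal pro-$p$ extension of $k$ unramified outside $S$ and $p$. Let $M_S$ be the extension of $K$ cut out by the $p$-adic realizations of all objects of $\MT(\cO_{K,S})$. Then
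\[
k_\infty\subset M_S\subset\Omega_S .
\]

\subsection{Main results}

The first part of the following theorem is our main result. The second part translates it into a statement about curves.

\begin{thmx}\label{thmA}
\leavevmode
\begin{enumerate}[label=\textup{\roman*)}]
\item If $K$ is abelian over $\QQ$, then $M_S=\Omega_S$ for every finite set $S$. Equivalently, $\Gal(\Omega_S/K)$ embeds into the group of $\Qp$-points of the motivic Galois group of $\MT(\cO_{K,S})$.
\item Let $N\in\{1,2,3,4,8\}$. The kernel of the outer action of $G_{\QQ(\mu_N)}$ on the geometric pro-$p$ fundamental group of $\mathbb G_m\smallsetminus\mu_N$ cuts out the maximal pro-$p$ extension of $\QQ(\mu_{Np})$ unramified outside $Np$.
\end{enumerate}
\end{thmx}

\begin{remark}
McCallum and Sharifi \cite{MS} observed that cup products of cyclotomic units govern the Galois action on the fundamental group at irregular primes. Sharifi \cite{Sh11} conjectured that these cup products are values of two-variable $p$-adic $L$-functions modulo the Eisenstein ideal, and Fukaya and Kato \cite{FK} brought Beilinson--Kato elements to bear on that conjecture. In \S\ref{sec_BK} we use their reciprocity law, at a generic cyclotomic twist. We assume neither Sharifi's conjecture nor those of Vandiver and Greenberg.
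\end{remark}

\begin{remark}
We do not treat $p=2$ or $3$. The hypothesis $p\ge5$ enters in Lemma~\ref{lemma_W} and in the results quoted in \S\ref{subsec_Hida}.
\end{remark}

\subsubsection{Non-abelian fields}
Modular forms are needed only when $X$ has a constituent in common with its Kummer dual. The rest of the argument applies to any Galois field whose $\mu$-invariant vanishes.

\begin{thmx}\label{thmB}
Let $K$ be Galois over $\QQ$. Suppose that $X$ is finitely generated over $\Zp$, and that the representations $X\otimes\Qpb$ and $\Hom(X,\Qpb(1))$ of $\Gal(k_\infty/\QQ)$ have no common irreducible constituent.
\begin{enumerate}[label=\textup{\roman*)}]
\item We have $M_\emptyset=\Omega_\emptyset$.
\item If $K$ is totally real or CM, then $M_S=\Omega_S$ for every finite set $S$.
\end{enumerate}
\end{thmx}

In case ii), Greenberg's conjecture for the maximal real subfield of $k$ says that $c$ acts by $-1$ on $X\otimes\Qpb$. It then acts by $+1$ on $\Hom(X,\Qpb(1))$. So the hypotheses of Theorem~\ref{thmB} follow from that conjecture together with Iwasawa's conjecture $\mu=0$ for $k$.

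\subsubsection{Layout}
In \S\ref{sec_groups} we give a criterion for a class of representations to be faithful on a free pro-$p$ group. In \S\ref{sec_twists} we show that a cohomology class splits over $M_\emptyset$ as soon as it deforms along cyclotomic twists. The obstructions lie in $H^2$.

In \S\ref{sec_active} we remove these obstructions by cup products. This is possible when the dual classes in $H^1_c$ are \emph{active} (Definition~\ref{defn_active}). Using transcendence, we prove that a non-zero class which splits over $M_\emptyset$ is active. It follows that activity for a representation implies activity for its Kummer dual (Theorem~\ref{thm_criterion}).

In \S\ref{sec_BK} we prove activity for odd characters, by specializing Beilinson--Kato elements at non-classical Eisenstein points. This needs a generation statement for modular symbols, which is proved in Appendix~\ref{sec_appendix}. We pass from $S=\emptyset$ to arbitrary $S$ in \S\ref{sec_tame}, and we deduce Theorems~\ref{thmA} and~\ref{thmB} in \S\ref{sec_proofs}.

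\section{Free pro-$p$ groups}\label{sec_groups}

\subsection{Conventions}
A \emph{representation} is continuous and of finite dimension over a finite extension of $\Qp$. We enlarge the coefficient field freely, and ``irreducible'' means absolutely irreducible. The trivial representation is denoted by $\one$. All cochains are continuous.

We shall use Kaplansky's theorem \cite{Kap}: a unital algebra of continuous $p$-adic functions on a profinite set is dense if it separates points.

\subsection{A faithfulness criterion}
Let $G$ be a profinite group, and let $J$ be a closed normal subgroup which is a free pro-$p$ group. Let $\mathscr D$ be a set of cocycles $f\colon G\to V_f$, where each $V_f$ is a representation of $G/J$. Let $\mathscr P$ be a class of pairs $(V,\varepsilon)$, where $\varepsilon\colon V\to\one$ is a surjection of representations of $G$. We assume that $(\one,\mathrm{id})\in\mathscr P$ and consider two conditions.

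\begin{itemize}[leftmargin=4em]
\item[\textbf{Sep)}] The homomorphisms $f|_J$, for $f\in\mathscr D$, separate the points of $J^{\rm ab}$.
\item[\textbf{Lift)}] Let $(V,\varepsilon)\in\mathscr P$ and $f\in\mathscr D$. There are a representation $U\supset V_f$ of $G/J$ and a class in $H^1(G,V\otimes U)$, mapping to the class of $f$ under $\varepsilon\otimes1$, such that the corresponding extension $0\to V\otimes U\to V'\xrightarrow{\varepsilon'}\one\to0$ satisfies $(V',\varepsilon')\in\mathscr P$.
\end{itemize}

\begin{lemma}\label{lemma_Magnus}
If \textup{\textbf{Sep)}} and \textup{\textbf{Lift)}} hold, then every $g\in J\smallsetminus\{1\}$ acts non-trivially on some member of $\mathscr P$.
\end{lemma}

\begin{proof}
Let $I^n$ be the closed powers of the augmentation ideal of $\Zp[[J]]$. Since $J$ is free, we have $\bigcap I^n=0$ and $I^n/I^{n+1}=(J^{\rm ab})^{\widehat\otimes n}$, and $J^{\rm ab}$ is a product of copies of $\Zp$.

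Let $f_1,f_2,\ldots\in\mathscr D$, and let $\mu_i$ be a linear form on $V_{f_i}$. We construct $(V_n,\varepsilon_n)\in\mathscr P$ and a linear form $\lambda_n$ on $V_n$ such that $I^n\ker\varepsilon_n=0$ and
\[
\lambda_n\bigl((x_1-1)\cdots(x_n-1)v\bigr)=\varepsilon_n(v)\prod_{i=1}^n\mu_i(f_i(x_i))\qquad(x_i\in J,\ v\in V_n).
\]
Start with $V_0=\one$. Obtain $V_n$ by applying \textbf{Lift)} to $V_{n-1}$ and $f_n$. Then $\ker\varepsilon_n=V_{n-1}\otimes U$, which is killed by $I^n$ because $IV_{n-1}\subset\ker\varepsilon_{n-1}$. The vector $(x_n-1)v$ lies in $V_{n-1}\otimes U$, and its image in $U$ is $\varepsilon_n(v)f_n(x_n)$. So we may extend $\mu_n$ to $U$ and take for $\lambda_n$ any extension of $\lambda_{n-1}\otimes\mu_n$.

Now suppose $g-1\in I^n\smallsetminus I^{n+1}$. Applying \textbf{Sep)} to one tensor factor at a time, we find $f_i$ and $\mu_i$ such that $\bigotimes_i\mu_i f_i$ does not vanish on the class of $g-1$. As $I^{n+1}V_n=0$, this value equals $\lambda_n((g-1)v)$ whenever $\varepsilon_n(v)=1$.
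\end{proof}

\section{Mixed Tate representations and cyclotomic twists}\label{sec_twists}

\subsection{Mixed Tate representations}
Let $G_{K,Sp}$ be the Galois group of the maximal extension of $K$ unramified outside $S$, $p$ and $\infty$. Let $\mathbf G_S$ be the Tannaka group of $\MT(\cO_{K,S})$ for the $p$-adic fibre functor. We denote by $\cT_S$ the class of Galois representations obtained from algebraic representations of $\mathbf G_S$ through $G_{K,Sp}\to\mathbf G_S(\Qp)$. Together they cut out $M_S$.

Every $V\in\cT_S$ has a weight filtration, whose graded piece of weight $-2m$ is a sum of copies of $\Qp(m)$. We say that $V$ has \emph{type $\ge m_0$} if only $m\ge m_0$ occur.

By \cite[\S\S1--2]{DG}, we have $H^1(\mathbf G_S,\Qp(m))=K_{2m-1}(\cO_{K,S})\otimes\Qp$ for $m\ge1$, and $H^2(\mathbf G_S,-)=0$. By Soul\'e's theorem \cite{So} (see also \cite{HM}), for $m\ge2$ the first group maps isomorphically onto $H^1(G_{K,Sp},\Qp(m))$, and $H^2(G_{K,Sp},\Qp(m))=0$. Hence
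\begin{equation}\label{eqn_Soule}
H^2(G_{K,Sp},V)=0\qquad\text{if $V$ has type $\ge2$.}
\end{equation}

Let $V$ have type $\ge1$, and let $V_1$ be its quotient of weight $-2$. We call a class in $H^1(G_{K,Sp},V)$ \emph{$S$-integral} if its image in $H^1(G_{K,Sp},V_1)$ lies in $\cO_{K,S}^\times\otimes V_1(-1)$. In type $\ge2$, every class is $S$-integral.

\begin{lemma}\label{lemma_MT}
The extension of $\one$ by $V$ defined by an $S$-integral class belongs to $\cT_S$.
\end{lemma}

\begin{proof}
The image of the class in the cohomology of the top weight quotient of $V$ comes from $\mathbf G_S$. It lifts to $H^1(\mathbf G_S,V)$, because $H^2(\mathbf G_S,-)=0$. Subtract this lift and use induction on the length of the weight filtration.
\end{proof}

\subsection{Galois cohomology}\label{subsec_cohomology}

\subsubsection{}
From now on we make the following assumption. It holds for abelian $K$ by the theorem of Ferrero and Washington \cite{FW}.
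\begin{itemize}[leftmargin=4em]
\item[$\boldsymbol\mu$\textbf{)}] The field $K$ is Galois over $\QQ$, and $X$ is finitely generated over $\Zp$.
\end{itemize}
It implies that $\Gal(\Omega_S/k_\infty)$ is a free pro-$p$ group for every $S$; see \cite[\S11.3]{NSW}.

Write $\Omega=\Omega_\emptyset$ and $M=M_\emptyset$. Both fields are Galois over $\QQ$. We put
\[
\cG=\Gal(\Omega/\QQ),\qquad F=\Gal(\Omega/k_\infty),\qquad \cN=\Gal(\Omega/M)\subset F,\qquad \bG=\cG/\cN .
\]
For a subfield $L\subset\Omega$, we set $\cG_L=\Gal(\Omega/L)$. Let $D$ be the image of $G_{\Qp}$ in $\cG$. Note that $\cG_K/F$ is a central subgroup of $\cG/F$ of index $[K:\QQ]$.

\subsubsection{}
For a representation $V$ of $\cG$, we write $H^i(V)=H^i(\cG,V)$. We define $H^i_c(V)$ by the usual cone, so that there is a long exact sequence
\[
\cdots\to H^i_c(V)\to H^i(V)\xrightarrow{\res}H^i(\Qp,V)\to H^{i+1}_c(V)\to\cdots.
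\]
The group $\cG_k$ computes the \'etale cohomology of $\cO_k[1/p]$ with $p$-primary coefficients \cite[(10.4.8)]{NSW}, and $H^i(V)$ is the space of $\Gal(k/\QQ)$-invariants in $H^i(\cG_k,V)$. So $H^i(V)=0$ for $i>2$, and Poitou--Tate duality says that the cup product pairing between $H^i_c(V)$ and $H^{3-i}(V^*(1))$ is perfect.

\subsubsection{}
Let $\Gamma$ be the Galois group of the $\Zp$-extension of $\QQ$, with topological generator $\gamma$. Put $\Lambda=\Zp[[\Gamma]]$, with the tautological Galois action, and let $\Lambda^\iota$ carry the inverse action. The letter $\kappa$ denotes a character $\Gal(\QQ(\mu_{p^\infty})/\QQ)\to\Qpb^\times$. We abbreviate $V\otimes\kappa$ to $V\kappa$, and ``almost all'' means all but finitely many.

\begin{lemma}\label{lemma_twists}
Let $V$ be a representation of $\cG$ and $T\subset V$ a stable lattice.
\begin{enumerate}[label=\textup{\roman*)}]
\item If $A$ is a $\cG_K$-module of finite type over $\Zp$, then $H^2(\cG_K,A\otimes\Lambda)$ is of finite type over $\Zp$. In particular, $H^2(\cG,T\otimes\Lambda)$ is killed by $[K:\QQ]\,\vartheta$ for some $\vartheta\in\Lambda\smallsetminus p\Lambda$.
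\item Let $\Sigma$ be a finite set of places containing $p$, $\infty$ and the primes ramified in $K$. For almost all $\kappa$ we have $H^2(V\kappa)=H^1_c(V\kappa)=0$, and $H^1(V\kappa)=H^1(G_{\QQ,\Sigma},V\kappa)$ has dimension $\dim(V\kappa)^{c=-1}$.
\item If $H^2(V)=0$, then $H^1(\cG,T\otimes\Lambda)[1/p]\to H^1(V)$ is surjective.
\item For large $m$, multiplication by $(\gamma-1)^{m-1}$ induces the zero map $H^2(V)\to H^2(V\otimes\Lambda/(\gamma-1)^m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $H^2(\cG_K,-)$ is right exact and $\cG_k$ is pro-$p$. By Nakayama's lemma and d\'evissage, i) reduces to the finiteness of $\varprojlim H^2(\cO_{k_n}[1/p],\mu_p)$. This follows from $\boldsymbol\mu$\textbf{)}, since $k_\infty$ has finitely many primes above $p$.

It follows that $\mathcal H=H^2(\cG,T\otimes\Lambda)[1/p]$ has finite dimension, and $H^2(V\otimes\Lambda/\mathfrak a)=\mathcal H/\mathfrak a\mathcal H$ for every non-zero ideal $\mathfrak a$. If $\gamma-1$ is surjective on $\mathcal H$, it is also injective, which gives iii). For $m>\dim\mathcal H$ we have $(\gamma-1)^{m-1}\mathcal H=(\gamma-1)^m\mathcal H$, which gives iv).

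The same description, applied to each $V\omega^i$, shows that $H^2(V\kappa)=0$ for almost all $\kappa$. The vanishing of $H^1_c$ follows by duality. For a prime $v\nmid p$ of $k$, the groups $H^j(\FF_v,V\kappa(-1))$ vanish for almost all $\kappa$. The localization sequence then identifies $H^i(V\kappa)$ with $H^i(G_{\QQ,\Sigma},V\kappa)$, and Tate's Euler characteristic formula gives the dimension.
\end{proof}

\subsection{Unobstructed classes}

\begin{proposition}\label{prop_unobstructed}
Let $V$ be a representation of $\bG$ with $H^2(V)=0$. Then every class in $H^1(V)$ vanishes on $\cN$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma_twists}(iii), it is enough to prove the following claim: if $A$ is a $\cG_K/\cN$-module of finite type over $\Zp$, then every $z\in H^1(\cG_K,A\otimes\Lambda)$ restricts to the zero homomorphism $\cN\to A\otimes\Lambda$.

Suppose first that $A$ is a submodule of some $V_0\in\cT_\emptyset$. For large $m$ divisible by $p-1$, the specialization of $z$ in $H^1(\cG_K,V_0(m))$ vanishes on $\cN$, by Lemma~\ref{lemma_MT}. These specializations are jointly injective on $A\otimes\Lambda$, so the claim holds for such $A$.

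Suppose next that $A$ is finite. The matrix coefficients of $\cT_\emptyset$ form an algebra which separates the points of $\cG_K/\cN$. By Kaplansky's theorem, the annihilators in $\Zp[[\cG_K/\cN]]$ of the members of $\cT_\emptyset$ have zero intersection. By compactness, the annihilator of a single $V_0$ kills $A$. The image of $\Zp[[\cG_K/\cN]]$ in $\End(V_0)$ embeds, as a left module, in a sum of copies of $V_0$. Hence there is an exact sequence $0\to A_1\to A_0\to A\to0$ with $A_0$ as in the first case.

Choose $\vartheta\in\Lambda\smallsetminus p\Lambda$ which kills $H^2(\cG_K,A_1\otimes\Lambda)$. Then $\vartheta z$ lifts to $A_0\otimes\Lambda$, so it vanishes on $\cN$. Since $\vartheta$ is injective on $A\otimes\Lambda$, the class $z$ vanishes on $\cN$ too. The general case follows by reduction modulo powers of $p$.
\end{proof}

\begin{proposition}\label{prop_unipotent}
Every $g\in F\smallsetminus\{1\}$ acts non-trivially on some representation of $\cG$ on which $F$ is unipotent.
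\end{proposition}

\begin{proof}
We apply Lemma~\ref{lemma_Magnus} with $G=\cG$ and $J=F$. Let $\mathscr P$ consist of all pairs $(V,\varepsilon)$ with $F$ unipotent on $V$. Let $\mathscr D$ consist of all cocycles with values in representations of $\cG/F$.

Put $Z=\cG_k/F\simeq\Zp$. The module $F^{\rm ab}$ is finitely generated over $\Zp[[Z]]$ and has no $p$-torsion. By the structure theorem, the maps $F^{\rm ab}\to(F^{\rm ab}/\vartheta)[1/p]$ separate points as $\vartheta$ runs over the distinguished polynomials. They are $\cG$-equivariant because $Z$ is central in $\cG/F$. They extend to cocycles on $\cG$ because $H^2(\cG/F,-)$ vanishes on representations. This proves \textbf{Sep)}.

The obstruction to lifting $f$ to $V\otimes V_f$ lies in $H^2(\ker\varepsilon\otimes V_f)$. By Lemma~\ref{lemma_twists}(iv), it vanishes once we embed $V_f$ in $U=V_f\otimes\Lambda/(\gamma-1)^m$ with $m$ large. This proves \textbf{Lift)}.
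\end{proof}

\section{Active classes: the abstract criterion}\label{sec_active}

\subsection{Definitions}\label{subsec_defs}
Let $\varphi$ be an irreducible representation of $\cG/F$. Every class in $H^1_c(\varphi)$ has a unique representative whose local component is zero. So we may identify $H^1_c(\varphi)$ with the space of cocycles $y\colon\cG\to\varphi$ which vanish on $D$.

Such a cocycle defines an affine action $g\cdot t=\varphi(g)t+y(g)$ of $\cG$ on the space of $\varphi$, and $D$ fixes the origin. Let $P_n$ be the representation of $\cG$ on polynomial functions of degree $\le n$. Evaluation at the origin is $D$-equivariant. For a representation $Q$ and $z\in H^1(Q\otimes P_n)$, we write
\[
z(0)\in H^1(\Qp,Q)
\]
for the image of $\res(z)$ under this evaluation.

The sequence $0\to\one\to P_1\to\varphi^*\to0$, together with its splitting over $D$, gives a connecting map
\[
\partial_y\colon H^1(Q\otimes\varphi^*)\longrightarrow H^2_c(Q).
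\]
Up to sign, it is the cup product with $y$. By construction,
\begin{equation}\label{eqn_partial}
\partial_y(z)=0\iff z\text{ has a lift }\tilde z\in H^1(Q\otimes P_1)\text{ with }\tilde z(0)=0 .
\end{equation}

\begin{defn}\label{defn_active}
The class $y$ is \emph{active} if there is a representation $Q$ of $\bG$ such that $\partial_y$ is non-zero on $H^1(Q\kappa\otimes\varphi^*)$ for infinitely many $\kappa$. We call $\varphi$ \emph{good} if every non-zero class in $H^1_c(\varphi)$, over every coefficient field, is active.
\end{defn}

\subsection{Removing obstructions}

\begin{proposition}\label{prop_efface}
Let $V$ be a representation of $\bG$ on which $F$ is unipotent. Suppose that $\psi^*(1)$ is good for every irreducible constituent $\psi$ of $V$. Then every class in $H^1(V)$ vanishes on $\cN$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop_unobstructed}, it suffices to embed $V$ in a representation of $\bG$ whose $H^2$ vanishes. Suppose that $V_1\subset V_2\subset V$ and $V_2/V_1=\psi$. We shall construct a representation $V'\supset V$ of $\bG$, with a filtration $V_1\subset V_2'\subset V'$, such that
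\[
H^2(V_2'/V_1)=0,\qquad V'/V_2'=V/V_2 .
\]
The construction uses only that $V$ is a representation of $\bG$ and that $\varphi=\psi^*(1)$ is good. So we can apply it to each original constituent in turn, and this proves the proposition.

Call a representation $R$ of $\bG$ \emph{allowed} if $H^2$ vanishes on $R$, on $R^*\otimes V_1$ and on $R^*\otimes V$. Let $y\in H^1_c(\varphi)=H^2(\psi)^*$ be non-zero. By activity and Lemma~\ref{lemma_twists}(ii), there are $Q$, $\kappa$ and $z\in H^1(Q\kappa\otimes\varphi^*)$ such that $\partial_y(z)\ne0$ and $R=(Q\kappa)^*(1)$ is allowed. We view $z$ as an element of $\Ext^1(R,\psi)$. By duality, there is $z'\in H^1(R)$ with $y\cup z\cup z'\ne0$.

As $y$ was arbitrary, the spaces $z\cup H^1(R)$ with $R$ allowed span $H^2(\psi)$. Taking a direct sum, we obtain a single allowed $R$ and an extension $0\to\psi\to\psi'\to R\to0$ whose connecting map $H^1(R)\to H^2(\psi)$ is surjective. Then $H^2(\psi')=0$.

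Since $H^2(R^*\otimes V_1)=0$, this extension lifts to an extension $V_2'$ of $R$ by $V_2$. Let $V'$ be its pushout along $V_2\subset V$. Since $H^2(R^*\otimes V)=0$, Proposition~\ref{prop_unobstructed} shows that $\cN$ acts trivially on $V'$.
\end{proof}

\subsection{Activity by transcendence}

\subsubsection{}
We need the following theorem. It has been applied to the $p$-adic rank of units by Waldschmidt and by Laurent \cite{La}, among others.

\begin{theorem}[Waldschmidt \cite{Wa}, Roy {\cite[Corollary~1]{Ro}}]\label{thm_Roy}
Consider a $d\times l$ matrix whose entries are $\overline\QQ$-linear combinations of $p$-adic logarithms of algebraic numbers. If the entries are linearly independent over $\overline\QQ$, then the rank of the matrix is at least $dl/(d+l)$.
\end{theorem}

We shall apply it to the units in an isotypic component for the following Artin representation.

\begin{lemma}\label{lemma_W}
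There is a representation $W$ of $\bG$ with finite image such that $W|_D$ is irreducible, $W^{F\cap D}=0$, and the numbers $d=\dim W$ and $d^+=\dim W^{c=1}$ satisfy $0<2d^+<d$.
\end{lemma}

\begin{proof}
Let $G=G_{\QQ,\{p,\infty\}}$. The groups $H^1(G,\FF_p)$ and $H^1(G,\FF_p(1))$ have dimension one, and the second is generated by the Kummer class of $p$. By Herbrand's theorem, the $\omega^{-1}$-part of the $p$-class group of $\QQ(\mu_p)$ is trivial. So $H^1(G,\FF_p(-1))$ injects into $H^1(\Qp,\FF_p(-1))$, which has dimension one. The Euler characteristic formula now shows that $H^1(G,\FF_p(-1))\neq0$, and that $H^2(G,\FF_p(j))=0$ for $j=0,\pm1$. Hence $H^2(G,\Zp(j))=0$ for these $j$.

Let $0\to\Zp\to A\to\Zp(-1)\to0$ be given by the Kummer class of $p$. Lift a non-zero class in $H^1(G,\FF_p(-1))$ to $H^1(G,A)$. We obtain a homomorphism from $G$ to the group $\mathcal U\rtimes\Zp^\times$ of upper triangular matrices over $\Zp$ with diagonal $(1,*,1)$. Here $\mathcal U$ is the Heisenberg group. Two applications of Proposition~\ref{prop_unobstructed}, for the base field $\QQ$, show that this homomorphism factors through the field cut out by $\MT(\ZZ)$. So it factors through $\bG$.

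The Frattini quotient of $\mathcal U\rtimes(1+p\Zp)$ is the sum of the three distinct characters $\omega$, $\omega^{-1}$ and $1$. The group $G_{\Qp(\mu_p)}$ maps onto each of them. Therefore $D$ maps onto $\mathcal U\rtimes\Zp^\times$.

Choose $m$ with $p^m>[K:\QQ]$. The Heisenberg group over $\ZZ/p^m$ has a unique irreducible representation with a given faithful central character, and its dimension is $p^m$. The cyclic group $(\ZZ/p^m)^\times$ acts trivially on the centre, so this representation extends to a representation $W$ of the semidirect product. Then $W|_D$ is irreducible. Irreducible representations of $D/(F\cap D)$ have dimension at most $[K:\QQ]$, so $W^{F\cap D}=0$.

Complex conjugation acts by inversion on $\mathcal U^{\rm ab}$, so it is not a scalar on $W$. As $d$ is odd, either $W$ or $W\omega$ satisfies $0<2d^+<d$.
\end{proof}

\subsubsection{}

\begin{lemma}\label{lemma_inactive}
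Suppose that $y\in H^1_c(\varphi)$ vanishes on $\cN$ and is not active. Let $Q$ be a representation of $\bG$ and let $n\ge0$. For almost all $\kappa$, every $z\in H^1(Q\kappa\otimes P_n)$ satisfies $z(0)\in\res H^1(Q\kappa)$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Multiplication induces a surjection $P_{n-1}\otimes\varphi^*\to P_n/P_{n-1}$. For almost all $\kappa$, Lemma~\ref{lemma_twists}(ii) lets us lift the image of $z$ in $H^1(Q\kappa\otimes P_n/P_{n-1})$ to a class $z_1\in H^1(Q\kappa\otimes P_{n-1}\otimes\varphi^*)$.

Since $y$ vanishes on $\cN$, the representation $Q\otimes P_{n-1}$ factors through $\bG$. So $\partial_y(z_1)=0$ for almost all $\kappa$. Lift $z_1$ as in \eqref{eqn_partial} and apply the multiplication $P_{n-1}\otimes P_1\to P_n$. We obtain $z_2\in H^1(Q\kappa\otimes P_n)$ with $z_2(0)=0$, and $z-z_2$ comes from $H^1(Q\kappa\otimes P_{n-1})$.
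\end{proof}

\begin{proposition}\label{prop_transcendence}
A non-zero class $y\in H^1_c(\varphi)$ which vanishes on $\cN$ is active.
\end{proposition}

\begin{proof}
Suppose that it is not. The orbit $Y=y(\cG)$ of the origin is a profinite set with more than one point. So the stabilizer of the origin lies in a proper open subgroup $\cG_B$. Thus $B$ is a number field with $[B:\QQ]\ge2$ and $D\subset\cG_B$.

Let $W$ be as in Lemma~\ref{lemma_W}. Let $\cO$ be the ring of integers of the coefficient field, and let $T$ be a stable $\cO$-lattice in $W(1)$. We shall obtain incompatible bounds for the rank $\rho$ of the restriction map
\[
H^1(\cG_B,W(1))\longrightarrow H^1(\Qp,W(1)).
\]

\smallskip\noindent a) \emph{An orthogonality relation.}
Let $C_n\subset C(Y,\cO)$ be the module of $\cO$-valued functions that are restrictions of polynomials of degree $\le n$. Let $C'\subset C(Y,\cO)$ be the module of functions on $\cG/\cG_B$. These are saturated submodules of finite rank. Write $\langle\,,\rangle$ for the local Tate pairing over $\cO[[\Gamma]]$. For $C=C_n$ or $C'$, we claim that
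\begin{equation}\label{eqn_orth}
\langle z(0),\res z'\rangle=0\qquad\text{for all }z\in H^1(\cG,T\otimes C\otimes\Lambda),\quad z'\in H^1(\cG,T^*(1)\otimes\Lambda^\iota).
\end{equation}

Let $C=C_n$. For almost all characters $\kappa$ of $\Gamma$, the specialization of $z$ lifts along $P_n\to C_n[1/p]$. By Lemma~\ref{lemma_inactive}, the specialization of $z(0)$ is the restriction of a global class. The pairing therefore vanishes at $\kappa$ by global reciprocity, and so it vanishes identically.

Let $C=C'$ and $j\ge1$. By Kaplansky's theorem, $C'/p^j\subset C_n/p^j$ for some $n$. By Lemma~\ref{lemma_twists}(i), there is $\vartheta\in\Lambda\smallsetminus p\Lambda$ such that the reduction of $[K:\QQ]\,\vartheta z$ modulo $p^j$ lifts to $H^1(\cG,T\otimes C_n\otimes\Lambda)$. As $\vartheta$ is not a zero divisor modulo $p^j$, the previous case gives $[K:\QQ]\langle z(0),\res z'\rangle\equiv0\pmod{p^j}$. Since $j$ is arbitrary, \eqref{eqn_orth} follows.

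\smallskip\noindent b) \emph{The upper bound.}
The two local Iwasawa cohomology groups have rank $d$ over $\cO[[\Gamma]]$, and the pairing between them is non-degenerate modulo torsion. By Lemma~\ref{lemma_twists}(ii) and (iii), the classes $\res z'$ span a module of rank $d-d^+$. By \eqref{eqn_orth} and Shapiro's lemma, the image of $H^1(\cG_B,T\otimes\Lambda)$ in $H^1(\Qp,T\otimes\Lambda)$ therefore has rank at most $d^+$. The latter module is free after localization at $(\gamma-1)$, because $H^0(\Qp,W(1))=0$.

The representation $W\otimes C'$ has finite image. By the finiteness of class groups, $H^2(W(1)\otimes C')$ injects into $H^2(\Qp,W(1)\otimes C')$. This local group vanishes by duality, since $F\cap D$ acts trivially on $Y$ and $W^{F\cap D}=0$. By Lemma~\ref{lemma_twists}(iii), every class in $H^1(\cG_B,W(1))$ comes from $H^1(\cG_B,T\otimes\Lambda)[1/p]$. We conclude that $\rho\le d^+$.

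\smallskip\noindent c) \emph{The lower bound.}
Choose a $\overline\QQ$-form of $W$, with basis $w_1,\dots,w_d$. Let $L\subset\Omega$ be a finite Galois extension of $\QQ$ containing $B$ and the field cut out by $W$. Let $u_i=\sum_ju_{ij}\otimes w_j$, for $1\le i\le l$, be a basis of $(\cO_L^\times\otimes W)^{\cG_B}$, with $u_{ij}\in\cO_L^\times\otimes\overline\QQ$. The restriction of $W$ to $\cG_B$ is irreducible and non-trivial, so Dirichlet's unit theorem gives
\[
l=r_1(B)\,d^++r_2(B)\,d\ \ge\ 2d^+ .
\]
Irreducibility also implies that the $u_{ij}$ are linearly independent over $\overline\QQ$. By the Baker--Brumer theorem \cite{Bru}, so are the numbers $\log_pu_{ij}$.

The logarithm of the local restriction of the Kummer class of $u_i$ is the vector $(\log_pu_{ij})_j$. Theorem~\ref{thm_Roy} and the inequality $d>2d^+>0$ now give
\[
\rho\ \ge\ \frac{dl}{d+l}\ \ge\ \frac{2dd^+}{d+2d^+}\ >\ d^+ .
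\]
This contradicts b).
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{thm_criterion}
Suppose that, for every irreducible representation $\varphi$ of $\cG/F$, at least one of $\varphi$ and $\varphi^*(1)$ is good. Then $M=\Omega$.
\end{theorem}

\begin{proof}
If $\varphi^*(1)$ is good, then every class in $H^1(\varphi)$ vanishes on $\cN$, by Proposition~\ref{prop_efface}. Proposition~\ref{prop_transcendence} then shows that $\varphi$ is good. So every $\varphi$ is good.

By Proposition~\ref{prop_efface} and induction on the length, $\cN$ acts trivially on every representation of $\cG$ on which $F$ is unipotent. Hence $\cN=1$, by Proposition~\ref{prop_unipotent}.
\end{proof}

\section{Beilinson--Kato elements at Eisenstein points}\label{sec_BK}

The goal of this section is the following theorem.

\begin{theorem}\label{thm_odd}
If $K$ is abelian over $\QQ$, then every odd character of $\cG/F$ is good.
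\end{theorem}

\subsection{The ordinary modular tower}\label{subsec_Hida}

\subsubsection{}
Let $N\ge1$ be prime to $p$. Let $X_1(Np^r)$ be the modular curve over $\QQ$ which classifies points of order $Np^r$. Put
\[
\bH=e\cdot\varprojlim_rH_1(X_1(Np^r)(\mathbb C),\Zp)=e\cdot\varprojlim_rT_pJ_1(Np^r).
\]
Here the Hecke operators act covariantly, and $e$ is the ordinary projector for $U_p$. Poincar\'e duality identifies $\bH$ with the module $H(1)$ of \cite{FK}, and our Hecke operators with the dual operators used there.

Let $\fh$ be Hida's cuspidal Hecke algebra acting on $\bH$. It is finite and flat over the weight algebra $\Lambda_{\rm wt}=\Zp[[1+p\Zp]]$. The module of ordinary $\Lambda_{\rm wt}$-adic cusp forms is $\bS=\Hom_{\Lambda_{\rm wt}}(\fh,\Lambda_{\rm wt})$.

For a compact unramified $\Zp[[G_{\Qp}]]$-module $A$, put $\bD(A)=(A\,\widehat\otimes\,\widehat{\ZZ}_p^{\rm ur})^{G_{\Qp}}$. This functor is exact, and $\bD(A)=A$ when the action is trivial. We use the following results of Hida and Ohta \cite{Hi,Oh95,Oh00}; see also \cite[\S1]{FK}.

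\begin{itemize}[leftmargin=4em]
\item[\textbf{H1)}] The $\fh[G_\QQ]$-module $\bH$ is finite free over $\Lambda_{\rm wt}$, generically free of rank two over $\fh$, and unramified outside $Np$. The Frobenius at $\ell\nmid Np$ has trace $T_\ell$ and determinant $\ell\langle\ell\rangle$. We write $\delta$ for the determinant character.
\item[\textbf{H2)}] There is an exact sequence of $\fh[G_{\Qp}]$-modules $0\to\bH_{\rm sub}\to\bH\to\bH_{\rm quo}\to0$. The module $\bH_{\rm sub}$ is free of rank one over $\fh$, the module $\bH_{\rm quo}$ is unramified, and there is a canonical isomorphism $\bD(\bH_{\rm quo})\simeq\bS$.
\item[\textbf{H3)}] There is a perfect $\Lambda_{\rm wt}$-valued pairing $(\,,)$ on $\bH$, for which $\fh$ is self-adjoint and the eigenspaces $\bH^\pm$ of $c$ are isotropic.
\end{itemize}
For $x,x'\in\bH$, we let $\pair{x}{x'}\in\bS$ be the map $t\mapsto(tx,x')$.

\subsubsection{}
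Put $\Lambda_N=\Zp[[\Gal(\QQ(\mu_{Np^\infty})/\QQ)]]$, and let $X_N$ be the unramified Iwasawa module of $\QQ(\mu_{Np^\infty})$. We make $\fh$ a $\Lambda_N$-algebra through $\delta^{-1}$. The Eisenstein ideal $I\subset\fh$ is generated by the elements $T_\ell-1-\ell\langle\ell\rangle$ for $\ell\nmid Np$ and $U_\ell-1$ for $\ell\mid Np$. Thus $\fh/I$ is a quotient of $\Lambda_N$.

\begin{theorem}[Mazur--Wiles, Wiles]\label{thm_MW}
Let $\fp\subset\Lambda_N$ be the kernel of an odd $\Qpb$-valued character of infinite order whose prime-to-$p$ conductor is $N$. Over the discrete valuation ring $(\Lambda_N)_\fp$, we have
\[
\len\,(\fh/I)_\fp\ \ge\ \len\,(X_N)_\fp .
\]
\end{theorem}

Indeed, by the main conjecture \cite{MW}, the right side is the multiplicity of $\fp$ as a zero of the Kubota--Leopoldt $L$-function. This multiplicity is at most the left side by \cite[Theorem~4.1]{Wi}. There is no trivial zero at $\fp$, since the character has infinite order.

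\subsubsection{}
For $x\in\ZZ[1/p]\smallsetminus\ZZ$, the ordinary projection of the modular symbol $\{x,\infty\}$ has zero boundary. It therefore defines an element $e\{x,\infty\}$ of $\bH$. The Mazur--Kitagawa $p$-adic $L$-function is
\[
\cL=\varprojlim_n\sum_{a\in(\ZZ/p^n)^\times}U_p^{-n}\,e\{a/p^n,\infty\}\,[a]\ \in\ \bH[[\Zp^\times]] .
\]
We write $\cL=\cL^++\cL^-$ with $\cL^\pm\in\bH^\pm[[\Zp^\times]]$. Then $[-1]\cL^\pm=\pm\cL^\pm$. The next result is proved in Appendix~\ref{sec_appendix}.

\begin{proposition}\label{prop_generation}
The elements $e\{x,\infty\}$, for $x\in\ZZ[1/p]\smallsetminus\ZZ$, generate $\bH$ over $\fh$.
\end{proposition}

Write $H^1_{\rm Iw}$ for Iwasawa cohomology along the $\mu_{p^\infty}$-tower. For $A$ compact and unramified, there is the Coleman map \cite[\S4]{FK}
\[
\Col\colon H^1_{\rm Iw}(\Qp,A(1))\longrightarrow\bD(A)[[\Zp^\times]] .
\]
We have multiplied it by $1-[1+p]$ to remove a possible pole. It is $\Zp[[\Zp^\times]]$-linear and functorial in $A$.

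The following theorem expresses the interpolation of Beilinson--Kato elements over $\fh$ and their explicit reciprocity law. The formula is understood after a twist, and possibly an inversion, of the variable in $\Zp^\times$. This normalization will not matter to us.

\begin{theorem}[Kato \cite{Ka}, Fukaya--Kato {\cite[\S3.2, \S\S4.3--4.4]{FK}}]\label{thm_FK}
For every $x\in\bH$, there is a class $\mathbf z_x\in H^1_{\rm Iw}(\ZZ[1/Np],\bH(1))$ whose image in $H^1_{\rm Iw}(\Qp,\bH_{\rm quo}(1))$ satisfies
\[
\Col(\mathbf z_x)=u\cdot\pair{x}{\cL}\qquad\text{in }\bS[[\Zp^\times]] .
\]
Here $u$ is a product of smoothing factors and Euler factors. Up to a unit, each of them has the form $1-t[a]$, with $t\in\fh$ and $a\in\Zp^\times$ of infinite order.
\end{theorem}

\subsection{Specialization at an Eisenstein point}\label{subsec_Eis}
Let $\varphi$ and $\fp$ be a character and its kernel as in Theorem~\ref{thm_MW}, and suppose that $(X_N)_\fp\ne0$. Then $\varphi$ extends to a homomorphism $\lambda\colon\fh\to\Qpb$ which kills $I$. Put $\fP=\ker\lambda$. Note that $\lambda\circ\delta=\varphi^{-1}$.

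\subsubsection{}
We use the lattice method of Ribet, Wiles and Ohta. Since $\varphi$ has infinite order, there is an element $\tau$ of the inertia group at $p$ with $\varphi(\tau)\ne1$. By \textbf{H2)}, we have a decomposition
\[
\bH_\fP=H_1\oplus H_2,\qquad H_1\simeq(\bH_{\rm quo})_\fP,\qquad H_2=(\bH_{\rm sub})_\fP=\fh_\fP\cdot x_0 ,
\]
where $\tau$ acts on $H_1$ by $1$ and on $H_2$ by $\delta(\tau)$. Write the action of $\sigma\in G_\QQ$ as $\left(\begin{smallmatrix}a_\sigma&b_\sigma\\c_\sigma&d_\sigma\end{smallmatrix}\right)$, with $b_\sigma\colon H_2\to H_1$. Then $b_\sigma=0$ for $\sigma\in G_{\Qp}$.

The trace is congruent to $1+\delta$ modulo $I$. Applying this to $\sigma$ and $\tau\sigma$, we see that $a_\sigma,d_\sigma\in\fh_\fP$ and
\begin{equation}\label{eqn_GMA}
a_\sigma\equiv1,\qquad d_\sigma\equiv\delta(\sigma),\qquad b_\sigma c_{\sigma'}=a_{\sigma\sigma'}-a_\sigma a_{\sigma'}\equiv0\pmod I .
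\end{equation}

By a \emph{functional} we mean a map $\nu\colon H_1\to\Qpb$ which is $\fh_\fP$-linear through $\lambda$. We extend it by zero on $H_2$. It then factors through $\bH_{\rm quo}$ and is $G_{\Qp}$-invariant. Let $\Sigma$ be a finite set of places as in Lemma~\ref{lemma_twists}(ii) which contains the divisors of $N$.

\begin{lemma}\label{lemma_nonvanishing}
Let $\nu$ be a non-zero functional. For infinitely many even $\kappa$, there is a class $z\in H^1(G_{\QQ,\Sigma},\bH\otimes\kappa)$ such that $\nu(\res z)\ne0$ in $H^1(\Qp,\kappa)$.
\end{lemma}

\begin{proof}
By \eqref{eqn_GMA}, the projector $(1-c)/2$ maps $H_2$ isomorphically onto a direct summand of $\bH^-_\fP$. Comparing ranks, we find that $\bH^-_\fP$ is free of rank one. By \textbf{H3)}, each of $\pair{\bH^-}{\bH^+}$ and $\pair{\bH^+}{\bH^-}$ then generates $\bS_\fP$.

As $\bD$ is exact, $\nu$ induces a non-zero $\fh$-linear map $\nu'\colon\bS\to\Qpb$. By Proposition~\ref{prop_generation}, the coefficients of $\cL^\pm$ generate $\bH^\pm$. So for each sign there is $x\in\bH$ with $\nu'\pair{x}{\cL^\pm}\ne0$. Moreover, $\lambda(u)$ is non-zero on every component of the character space of $\Zp^\times$.

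We now apply Theorem~\ref{thm_FK} and the functoriality of $\Col$. For each of the two parities, we obtain $x\in\bH$ and a component of that parity on which $\nu(\res\mathbf z_x)$ is not torsion. Almost all of its specializations on this component are non-zero. We choose the parity for which the resulting twists of $\bH$ are even.
\end{proof}

\subsubsection{}
Put $P=H_1/IH_1$ and $\beta(\sigma)=\delta(\sigma)^{-1}b_\sigma x_0\in P$. By \eqref{eqn_GMA}, the map $\beta$ is a cocycle with values in $P\otimes\delta^{-1}$. It vanishes on $G_{\Qp}$.

\begin{lemma}\label{lemma_lattice}
The module $P$ is a Galois submodule of $\bH_\fP/I\bH_\fP$, and $\beta$ induces an isomorphism $(X_N)_\fp\to P$.
\end{lemma}

\begin{proof}
We first show that the vectors $b_\sigma x_0$ generate $H_1$. If they do not, some non-zero functional $\nu$ kills them all. Such a $\nu$ is $G_\QQ$-invariant. Lemma~\ref{lemma_nonvanishing} then gives $H^1(G_{\QQ,\Sigma},\kappa)\ne0$ for infinitely many even $\kappa$, contrary to Lemma~\ref{lemma_twists}(ii). Now \eqref{eqn_GMA} gives $c_\sigma H_1\subset IH_2$, which is the first assertion.

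The restriction of $\beta$ to $G_{\QQ(\mu_{Np^\infty})}$ is an equivariant homomorphism. It is unramified at $p$ and outside $Np$. Let $\ell\mid N$. The inertia group at $\ell$ acts trivially by conjugation on its maximal pro-$p$ quotient, while $\varphi$ is ramified at $\ell$. So the homomorphism is unramified at $\ell$ as well, and we obtain a map $(X_N)_\fp\to P$.

The image of $\beta$ in the cokernel of this map is inflated from an abelian group on which $\varphi\ne1$. It is therefore a coboundary. Since it vanishes at $\tau$, it is zero. The values of $\beta$ generate $P$, so the cokernel is zero.

Finally, $H_1$ is a faithful $\fh_\fP$-module, so the Fitting ideal of $P$ over $(\fh/I)_\fp$ is zero. Hence $\len P\ge\len(\fh/I)_\fp\ge\len(X_N)_\fp$, and the surjection is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_odd}]
Let $\varphi$ be an odd character of $\cG/F$ with prime-to-$p$ conductor $N$, and let $y\in H^1_c(\varphi)$ be non-zero. If $y$ maps to zero in $H^1(\varphi)$, it is active by Proposition~\ref{prop_transcendence}. We may therefore assume that its image is non-zero.

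The restriction of $y$ to $\ker\varphi$ is then a non-zero homomorphism. It vanishes on the decomposition groups at $p$. It also vanishes on the inertia groups of $\cG$ away from $p$, since these are finite. By the finiteness of class numbers, $\varphi$ has infinite order.

As $H^1(\QQ(\mu_{Np^\infty})/\QQ,\varphi)=0$, the cocycle $y$ induces a non-zero map $(X_N)_\fp\to\Qpb$. By Lemma~\ref{lemma_lattice}, there is a non-zero functional $\nu$ such that $y$ and $\nu\circ\beta$ agree on $G_{\QQ(\mu_{Np^\infty})}$. Their difference is a coboundary which vanishes at $\tau$, so $y=\nu\circ\beta$.

Let $t\in P_1$ be the coordinate function, so that $\sigma t=\varphi(\sigma)^{-1}(t-y(\sigma))$. By Lemma~\ref{lemma_lattice} and \eqref{eqn_GMA}, the map
\[
\bH_\fP\longrightarrow P_1,\qquad x_1+hx_0\longmapsto\nu(x_1)-\lambda(h)\,t\qquad(x_1\in H_1,\ h\in\fh_\fP)
\]
is $G_\QQ$-equivariant. Its composite with evaluation at the origin is $\nu$. So Lemmas~\ref{lemma_nonvanishing} and \ref{lemma_twists}(ii) give infinitely many even $\kappa$ for which $H^1(\kappa)=0$ and some $z\in H^1(\kappa\otimes P_1)$ has $z(0)\ne0$.

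Let $\bar z\in H^1(\kappa\varphi^{-1})$ be the image of $z$. Since $H^1(\kappa)=0$, the class $z$ is the only lift of $\bar z$. By \eqref{eqn_partial}, we have $\partial_y(\bar z)\ne0$. Thus $y$ is active, with $Q=\one$.
\end{proof}

\section{Tame ramification}\label{sec_tame}

Throughout this section, $K$ is totally real or CM. The fields $k_n$, for $n\geq1$, are then CM fields.

\subsection{Separation of Frobenius elements}

\begin{proposition}\label{prop_Frobenius}
Let $L=k_n$ with $n\ge1$. Distinct primes $\fq_1,\fq_2\nmid p$ of $L$ have distinct Frobenius conjugacy classes in $\cG_L$.
\end{proposition}

\begin{proof}
Suppose first that $\fq_2=\bar\fq_1$. Let $h$ be the class number of $L$. For an ideal $\mathfrak a$ prime to $p$, write $\mathfrak a^h=(\alpha)$. The number $\log_p(\alpha/\bar\alpha)$ does not depend on the choice of $\alpha$, because $L$ is a CM field. By class field theory, it defines a continuous homomorphism $\cG_L\to\Qpb$. Its values at the Frobenius elements of $\fq_1$ and $\fq_2$ are non-zero and opposite, hence distinct.

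Otherwise, $\fq_1$ and $\fq_2$ lie over distinct primes $v_1$ and $v_2$ of the maximal real subfield $L^+$. Choose a totally definite quaternion algebra over $L^+$ which is split at every finite prime not dividing $p$. Let $\mathbf B$ be its multiplicative group modulo the centre, and let $U^p$ be the standard maximal compact subgroup away from $p$. Let $U_1$ be a torsion-free open pro-$p$ subgroup of $\mathbf B(L^+\otimes\Qp)$, and let $U_1\supset U_2\supset\cdots$ be open normal subgroups with trivial intersection. The group $U_1/U_j$ acts freely on the finite set
\[
Z_j=\mathbf B(L^+)\backslash\mathbf B(\mathbb A_{L^+,f})/U^pU_j .
\]

Localize $\Zp[Z_j]$ at the maximal ideal generated by $p$ and the operators $T_v-1-\mathrm Nv$ for $v\nmid p$. The result is a direct summand which contains the constant functions. It is therefore a non-zero free $\Zp[U_1/U_j]$-module, and its $\Zp$-rank is at least $|Z_j|/|Z_1|$.

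Let $(a_v)$ be a system of eigenvalues in this summand. There is a two-dimensional representation of $G_{L^+}$, unramified outside $p$, with determinant $\chi$ and Frobenius traces $a_v$. This follows from the Jacquet--Langlands correspondence and \cite{Ta}, or from class field theory when the automorphic representation is a character. The residual semisimplification is $1\oplus\omega$, so the restriction to $G_L$ factors through $\cG_L$. The trace at $\fq_i$ is $\phi_i(a_{v_i})$, where $\phi_i(x)$ is $x$ or $x^2-2\mathrm Nv_i$ according to the residue degree.

Suppose that the two Frobenius classes coincide. Then, for every $j$, a proportion at least $1/|Z_1|$ of the joint eigenvalues of $(T_{v_1},T_{v_2})$ on $\mathbb C[Z_j]$ lie on the curve $\phi_1(x_1)=\phi_2(x_2)$.

This is ruled out by equidistribution, as in \cite{Se}. Fix a non-trivial double coset supported at $v_1v_2$. Only finitely many elements of $\mathbf B(L^+)$ contribute to the trace of its Hecke operator on $\mathbb C[Z_1]$, and they are all different from $1$. Such an element contributes on $\mathbb C[Z_j]$ only if a fixed conjugate of its component at $p$ lies in $U_j$. So the trace is zero for large $j$. The normalized joint spectral measures therefore converge weakly to the product of the Plancherel measures at $v_1$ and $v_2$. This limit is absolutely continuous, and the curve is closed. Hence the mass of the curve tends to zero.
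\end{proof}

\begin{lemma}\label{lemma_centralizer}
Suppose that $M=\Omega$. Let $v\nmid p$ be a prime of $K$, and let $D_v\subset\cG_K$ be a decomposition group at $v$, with Frobenius element $\sigma_v$. Then $D_v$ is the centralizer of $\sigma_v$ in $\cG_K$.
\end{lemma}

\begin{proof}
Let $\tilde v$ be the prime of $\Omega$ which defines $D_v$, and let $g$ commute with $\sigma_v$. The primes $\tilde v$ and $g\tilde v$ have the same Frobenius element over $k_n$. By Proposition~\ref{prop_Frobenius}, they lie over the same prime of $k_n$. As $n$ is arbitrary, we have $g\in D_vF$, and we may assume that $g\in F$.

Let $V\in\cT_\emptyset$. The eigenspaces of $\sigma_v$ split the weight filtration of $V$. The element $g$ preserves these eigenspaces and acts trivially on the graded pieces. So $g$ acts trivially on $V$. As $M=\Omega$, we get $g=1$.
\end{proof}

\subsection{Adding primes}

\begin{theorem}\label{thm_tame}
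If $M_\emptyset=\Omega_\emptyset$, then $M_S=\Omega_S$ for every finite set $S$.
\end{theorem}

\begin{proof}
We may assume that $S$ contains no prime above $p$. Put $G=\Gal(\Omega_S/K)$ and $J=\Gal(\Omega_S/\Omega)$. The group $J$ is free pro-$p$, being closed in $\Gal(\Omega_S/k_\infty)$. It suffices to show that $\cT_S$ is faithful on $J$. Note that every cocycle of $G_{K,Sp}$ with values in a member of $\cT_S$ factors through $G$.

We apply Lemma~\ref{lemma_Magnus}. Let $\mathscr P$ consist of the pairs $(V,\varepsilon)$ where $V\in\cT_S$ is an extension of $\one$ by a member of type $\ge1$. Let $\mathscr D$ consist of the $S$-integral cocycles with values in members of $\cT_\emptyset$ of type $\ge1$. For $f\in\mathscr D$, the representation $\ker\varepsilon\otimes V_f$ has type $\ge2$. By \eqref{eqn_Soule}, the class of $f$ lifts to $V\otimes V_f$, and the lift is again $S$-integral. Lemma~\ref{lemma_MT} gives \textbf{Lift)} with $U=V_f$.

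It remains to verify \textbf{Sep)}. For $v\in S$, let $t_v\in J$ generate the inertia group at a prime above $\tilde v$. The conjugates of the $t_v$ generate $J$, and $\sigma_v$ acts on the class of $t_v$ by $\chi(\sigma_v)$. So we have a surjection
\begin{equation}\label{eqn_inertia}
\bigoplus_{v\in S}\Zp[[\cG_K/D_v]]\longrightarrow J^{\rm ab},\qquad gD_v\longmapsto\chi(g)^{-1}\,g\cdot t_v .
\end{equation}

Fix $v\in S$. Let $V\in\cT_\emptyset$ have type $\ge0$, and let $w\in V$ be fixed by $\sigma_v$. Let $V_0$ be the weight zero quotient of $V$. For every $v'\in S$, the invariants of $\sigma_{v'}$ in $V$ map isomorphically onto $V_0$. Choose an $S$-unit whose divisor is a non-zero multiple of $v$, and tensor its Kummer class with the image of $w$ in $V_0$. By \eqref{eqn_Soule}, this class lifts to a cocycle $f\in\mathscr D$ with values in $V(1)$.

Each $f(t_{v'})$, viewed in $V$, is fixed by $\sigma_{v'}$. It is thus determined by its image in $V_0$. After scaling, we have $f(t_v)=w$ and $f(t_{v'})=0$ for $v'\ne v$. The composite of \eqref{eqn_inertia} with $f$ then sends a tuple of measures $(m_{v'})$ to $\int gw\,dm_v(g)$.

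As $V$, $w$ and the linear form $\mu$ on $V$ vary, the functions $g\mapsto\mu(gw)$ form a unital algebra on $\cG_K/D_v$. By Kaplansky's theorem, \textbf{Sep)} will follow once we know that this algebra separates points.

So suppose that $g\in\cG_K$ fixes every such $w$. Given $V'\in\cT_\emptyset$, let $V\subset\End(V')$ be the space of endomorphisms which preserve the weight filtration. It has type $\ge0$, and we may take for $w$ the image of $\sigma_v$. Hence $g$ commutes with $\sigma_v$ on every $V'$. Since $M=\Omega$, they commute in $\cG_K$. Lemma~\ref{lemma_centralizer} gives $g\in D_v$, as required.
\end{proof}

\section{Proofs of the main results}\label{sec_proofs}

\begin{proof}[Proof of Theorem~\ref{thmA}]
i) Every irreducible representation $\varphi$ of $\cG/F$ is a character, and one of $\varphi$ and $\varphi^{-1}\chi$ is odd. The assertion follows from Theorems~\ref{thm_odd}, \ref{thm_criterion} and \ref{thm_tame}.

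ii) Take $K=\QQ(\mu_N)$, and let $S$ be the set of primes dividing $N$. The curve has good reduction outside $S$, and $G_K$ acts on its first homology by $\chi$. So the field cut out by the outer action lies in $\Omega_S$.

Conversely, suppose that $\sigma\in G_K$ acts by an inner automorphism of the pro-$p$ fundamental group, based at the standard tangential point at $0$. Then $\chi(\sigma)=1$. Let $x_0$ and $x_1$ be the standard loops around $0$ and $1$, and let $f_\sigma$ be the cocycle of the straight path from $0$ to $1$. Thus $\sigma(x_0)=x_0$ and $\sigma(x_1)=f_\sigma^{-1}x_1f_\sigma$.

The centralizer of $x_i$ is $x_i^{\Zp}$. Hence $\sigma$ is conjugation by some $x_0^a$, and $f_\sigma=x_1^bx_0^{-a}$ for some $b$. The functions $t$ and $1-t$ have leading coefficient $1$ at both ends of the path, so Kummer theory gives $a=b=0$. Therefore $\sigma$ acts trivially on the torsor of paths from $0$ to $1$.

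This torsor generates $\MT(\cO_{K,S})$, by \cite{Br} for $N=1$ and by \cite{De} for $N=2,3,4,8$. So $\sigma$ fixes $M_S$, which equals $\Omega_S$ by i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $\varphi$ be an irreducible representation of $\cG/F$ which does not occur in $X\otimes\Qpb$, and let $y\in H^1_c(\varphi)$. The restriction $y|_F$ is an equivariant homomorphism which vanishes on every decomposition group above $p$. It factors through $X$, so it is zero. By Proposition~\ref{prop_transcendence}, $\varphi$ is good.

By hypothesis, $\varphi$ and $\varphi^*(1)$ never both occur in $X\otimes\Qpb$. Part i) now follows from Theorem~\ref{thm_criterion}, and part ii) from Theorem~\ref{thm_tame}.
\end{proof}

\appendix

\section{Modular symbols with $p$-power denominator}\label{sec_appendix}

We prove Proposition~\ref{prop_generation}. As in the usual proofs of Ihara's lemma, the key input is a property of $\mathrm{SL}_2(\ZZ[1/p])$. Related questions on symbols with $p$-power denominator are studied in \cite{KS,CD}.

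\subsection{Reduction to a finite level}
Fix $r,m\ge1$. Let $A$ be the quotient of $e\,H_1(X_1(Np^r),{\rm cusps};\ZZ/p^m)$ by the Hecke submodule generated by the $e\{x,\infty\}$ with $x\in\ZZ[1/p]\smallsetminus\ZZ$. The absolute homology is generated by the symbols $\{\infty,g\infty\}$ with $g\in\Gamma_1(Np^r)$. By compactness, it is enough to show that they all map to zero in $A$.

Let $G=\GL_2(\Qp)$ and $\Delta^0=\mathrm{Div}^0(\PP^1(\QQ))$. Let $\widetilde\Gamma\subset\GL_2(\ZZ[1/p])$ be the group of matrices with positive determinant and bottom row congruent to $(0,1)$ modulo $N$. Then $G=\widetilde\Gamma\cdot\GL_2(\Zp)$ and $\widetilde\Gamma\cap\GL_2(\Zp)=\Gamma_1(N)$. Put
\[
\Pi=\Hom_{\widetilde\Gamma}\bigl(\Delta^0,C(G,\ZZ/p^m)\bigr)=\Hom_{\Gamma_1(N)}\bigl(\Delta^0,C(\GL_2(\Zp),\ZZ/p^m)\bigr),
\]
with $G$ acting by right translation. Since $\Delta^0$ is finitely generated over $\ZZ[\Gamma_1(N)]$, the representation $\Pi$ is smooth and admissible.

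Let $K_1\subset\GL_2(\Zp)$ consist of the matrices with bottom row congruent to $(0,1)$ modulo $p^r$. Evaluation at $1\in G$ identifies $\Pi^{K_1}$ with $\Hom_{\Gamma_1(Np^r)}(\Delta^0,\ZZ/p^m)$. Under this identification, $\sum_j\left(\begin{smallmatrix}p&j\\0&1\end{smallmatrix}\right)$ is dual to $U_p$, and the centre acts by diamond operators. The dual $A^\vee$ is thus a finite submodule of Emerton's ordinary part of $\Pi$, stable under the diagonal torus.

\subsection{Measures on $\PP^1(\Qp)$}
By Emerton's adjunction theorem \cite[Theorem~4.4.6]{Em}, the inclusion of $A^\vee$ extends to a $G$-equivariant map
\[
\mathscr I=\Ind_{\overline B}^GA^\vee\longrightarrow\Pi,\qquad f\longmapsto\Phi_f .
\]
Here $\overline B$ is the lower triangular Borel subgroup. We regard $\mathscr I$ as a space of locally constant sections over $\PP^1(\Qp)$, through $\overline Bg\mapsto g^{-1}0$. Then $A^\vee$ is identified with the sections that are supported on $\Zp$ and invariant under translation by $\Zp$.

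For $\xi\in\Delta^0$, define a linear form $\mu(\xi)$ on $\mathscr I$ by $\mu(\xi)(f)=\Phi_f(\xi)(1)$. The map $\mu$ is $\widetilde\Gamma$-equivariant.

A section which vanishes at $0$ and $\infty$ is a sum of sections $bf$, where $f\in A^\vee$ and $b=\left(\begin{smallmatrix}p^j&x\\0&1\end{smallmatrix}\right)\in\widetilde\Gamma$ with $x\notin p^j\Zp$. By the definition of $A$, we have
\[
\mu\{0,\infty\}(bf)=\Phi_f\{-x/p^j,\infty\}(1)=0 .
\]
Hence $\mu\{0,\infty\}=\mu_\infty-\mu_0$, where $\mu_s$ factors through the fibre at $s$. The form $\mu_\infty$ is fixed by the upper unipotent matrices, and $\mu_0$ is fixed by the lower ones.

Consider the cocycle
\[
g\longmapsto\mu\{\infty,g\infty\}-(g-1)\mu_\infty
\]
on $\widetilde\Gamma$. It vanishes on upper unipotent matrices. It also vanishes on lower unipotent matrices, since $\{\infty,g\infty\}=(g-1)\{0,\infty\}$ for those. By the theorem of Vaserstein and Liehl \cite{Va,Li}, the subgroups $\left(\begin{smallmatrix}1&\ZZ[1/p]\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\N\ZZ[1/p]&1\end{smallmatrix}\right)$ generate $\widetilde\Gamma\cap\mathrm{SL}_2(\ZZ[1/p])$. The cocycle therefore vanishes on $\Gamma_1(N)$.

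Let $g\in\Gamma_1(Np^r)$. Then $\mu\{\infty,g\infty\}=(g-1)\mu_\infty$ is supported at $\infty$ and $g\infty$. Neither point lies in $\Zp$, so this form kills $A^\vee$. Thus $\{\infty,g\infty\}$ maps to zero in $A$, and Proposition~\ref{prop_generation} is proved.\qed

\end{document}
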